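\documentclass[a4paper,11pt]{article}
\usepackage[plain]{fullpage}
\usepackage{amsmath,amssymb,amsthm}

\swapnumbers
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheoremstyle{sectstyle}{6pt}{6pt}{}{}{\bfseries}{}{5pt}{}
\theoremstyle{sectstyle}
\newtheorem{sect}[thm]{}
\numberwithin{equation}{section}

\makeatletter
\renewcommand{\subsection}{\@startsection{subsection}{2}{\z@}{-3.25ex plus -1ex minus -.2ex}{-1em}{\bfseries}}
\makeatother

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\ev}{\varepsilon}
\DeclareMathOperator{\supp}{supp}
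\DeclareMathOperator{\Hom}{Hom}

\title{Sections, Analytic Coverings and Rational Points\\ of $p$-adic Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{quotation}
\noindent\small\textbf{Abstract.}
We prove the section conjecture for all quasi-projective varieties over a $p$-adic field, with de Jong's fundamental group of the associated analytic space in place of the profinite one: rational points correspond bijectively to conjugacy classes of sections. The dimension is arbitrary, and the variety need not be hyperbolic, smooth or proper. On the way we prove a $p$-adic form of Stein's theorem on coverings of Stein spaces.
\end{quotation}

\section*{Introduction}

\subsection*{Sections in higher dimension.}
Let $k$ be a $p$-adic field and $X/k$ a geometrically connected variety. A rational point of $X$ gives a conjugacy class of sections of the map $\pi_1(X)\to G_k$ from the profinite fundamental group to the absolute Galois group. The $p$-adic section conjecture says that this is a bijection between points and classes of sections when $X$ is a smooth projective curve of genus $\geq 2$. Its birational form is due to Koenigsmann (\cite{Koe}, see also \cite{Pop}, \cite{Stix}) and a valuative form to Pop and Stix (\cite{PS}). Bresciani proved a version for the toric fundamental group, which covers abelian varieties as well (\cite{Bre}). A proof of the conjecture itself is given in the recent preprint \cite{OAI}.

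For a general variety $\pi_1(X)$ is too small: it cannot tell two points of $\PP^N$ apart. This is one reason to study homotopy rational points, i.e., splittings of the whole profinite \'etale homotopy type (\cite{Pal}, \cite{HS}). J.~Schmidt used them in \cite{Sch1} to follow a section into reductions of a curve that are not $K(\pi,1)$-spaces. But the higher homotopy groups do not repair the conjecture. By \cite{Sch2}, every Brauer--Severi variety over $k$ of $p$-primary period has a homotopy rational point, whether it is split or not. This leaves the question
\begin{center}
(\dag)~\parbox[t]{13.5cm}{\textit{Is there an invariant, defined by \'etale coverings, whose Galois sections are the rational points for varieties of every type and dimension?}}
\end{center}

\subsection*{Sections of the analytic fundamental group.}
We show that there is one, and that it involves no higher homotopy. It suffices to allow coverings of infinite degree. Following de Jong (\cite{dJ}), a \textbf{covering} of the analytic space of $X$ is a map which is, locally on the base, a disjoint union of finite \'etale maps. The automorphisms of a fibre functor on coverings form a topological group $\Pi_X$. It comes with a homomorphism $\Pi_X\to G_k$, whose kernel we call $\Delta_X$. Our main result is the following (see Thm.~\ref{thm:main}, below).

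\bigskip\noindent\textbf{Theorem A.} {\itshape
Let $X$ be a geometrically connected quasi-projective variety over a finite extension $k$ of $\QQ_p$. Then the natural map
\[
X(k)\longrightarrow\{\text{continuous sections of }\Pi_X\to G_k\}\,/\,\Delta_X\text{-conjugacy}
\]
is bijective.}

\bigskip
The theorem applies to projective spaces, Brauer--Severi varieties, K3 surfaces and abelian varieties alike. For open varieties it says in addition that there are no cuspidal sections. It concerns $\Pi_X$ and not $\pi_1(X)$: we neither use nor reprove the theorem of \cite{OAI} on curves, and we prove nothing about the conjecture over number fields.

The proof has three parts. The first provides functions. Pulling back the period map of Gross and Hopkins, we find a covering of $X$ which is a closed subspace of an open polydisc. (That this map makes $\Pi_{\PP^N}$ large goes back to \cite{dJ}; see also \cite{Howe}.) To control all further coverings, we prove an analogue of the theorem of Stein \cite{Ste} (see Thm.~\ref{thm:stein}, below).

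\bigskip\noindent\textbf{Theorem B.} {\itshape
Let $Y$ be a covering of a closed analytic subspace of the open unit polydisc over $k$. Then $\HH^q(Y,\cF)=0$ for every coherent sheaf $\cF$ on $Y$ and every $q\geq1$.}

\bigskip
Here we carry the bump method of Grauert and Andreotti--Grauert (\cite{Gra}, \cite{AG}) over to Berkovich spaces.

The second part is arithmetic. Using the torsors cut out by the $p$-adic logarithm, we define the value of an analytic function at a section. It is linear by Tate's computation of $\HH^1(G_k,\mathbb{C}_p)$; this step is close to Fontaine's description of the extensions of $\mathbb{C}_p$ by $\QQ_p(1)$ in \cite{Fon}. An estimate obtained from unramified extensions then shows that the value is multiplicative. By Thm.~B it is the value at a point, and we get a map from the fibre functor of the section to that of a rational point.

Since fibres are infinite, this map is not bijective for formal reasons. The third part proves that it is, by extending Artin--Schreier torsors over a perfectoid tower.

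\subsection*{Applications.}
Thm.~A characterizes the varieties that have a rational point, and also the profinite sections that come from one (see Cor.~\ref{cor:app}, below).

\bigskip\noindent\textbf{Corollary C.} {\itshape
Let $X$ be as in Thm.~A. Then $X(k)\neq\emptyset$ if and only if $\Pi_X\to G_k$ splits. A conjugacy class of sections of $\pi_1(X)\to G_k$ comes from a rational point if and only if it lifts to $\Pi_X$.}

\bigskip
In particular, for sections that lift, the specialization problem of \cite{Sch1} has a positive answer in every dimension.

\subsection*{Notation.}
Throughout, $k$ is a finite extension of $\QQ_p$ with valuation ring $\fo$. We fix an algebraic closure $\bar k$, with valuation ring $\bar\fo$ and completion $C$, and we normalize $|p|=1/p$. The letter $K$ denotes a finite extension of $k$ in $\bar k$, and $\HH^q(K,-)$ is the continuous cohomology of $G_K$. Varieties are reduced, and a variety and its analytic space are denoted by the same letter.

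Analytic spaces are separated, good, strictly analytic spaces in the sense of \cite{Ber}, and topological terms refer to the Berkovich topology. Affinoid spaces over $k$ are metrizable, so open subsets of $\sigma$-compact analytic spaces are $\sigma$-compact. The sections of a coherent sheaf over a $\sigma$-compact space form a Fr\'echet space. For reduced $Y$ we give $\cO(Y)$ the topology of uniform convergence on compact sets, which is this Fr\'echet topology if $Y$ is $\sigma$-compact. We write $D^n$ for the open unit polydisc, $t_1,\dots,t_n$ for its coordinates and $\|t\|=\max|t_i|$. The $p$-adic logarithm is $\log$, the real one is $\ln$, and $\ln^+=\max(\ln,0)$.

\section{Preliminaries: Coverings and sections}

\subsection*{Coverings.}
We recall the definitions of \cite{dJ} \S2 and add some terminology.

\begin{sect}\label{p:cov}
A morphism $Y\to S$ is \textbf{ind-finite} if $Y$ is a disjoint union of spaces that are finite over $S$. It is \textbf{locally ind-finite} if this holds over the members of an open cover of $S$. A \textbf{covering} is an \'etale, locally ind-finite morphism. Coverings are stable under base change, fibre products and passage to open and closed subspaces, and a morphism between two coverings of $S$ is a covering.

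A composition of coverings need not be a covering. We call a covering \textbf{small} if it is ind-finite over every relatively compact open subset. This property is stable under base change. If $Z\to Y$ is small and $Y\to S$ is a covering, then $Z\to S$ is a covering. Indeed, let $Y$ be ind-finite over $U^+$ and let $U$ be open and relatively compact in $U^+$. The part over $U$ of each finite piece is relatively compact in $Y$, so $Z$ is ind-finite over $U$.
\end{sect}

\begin{sect}\label{p:charts}
Let $\pi:Y\to S$ be locally ind-finite, with $S$ $\sigma$-compact and $Y$ connected. Choose a locally finite open cover $(U_\alpha)$ of $S$ such that each $U_\alpha$ is relatively compact in an open set $U_\alpha^+$ over which $\pi$ is ind-finite. Decompose $\pi^{-1}(U^+_\alpha)$ into finite pieces, and call their non-empty intersections with $\pi^{-1}(U_\alpha)$ the \textbf{charts} over $U_\alpha$.

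The charts form a locally finite cover of $Y$ by relatively compact open sets. Join two charts by an edge if they meet. The resulting graph is connected and locally finite. Let $h(V)$ be the distance of the chart $V$ from a fixed one. Then $h$ takes each value only finitely often. In particular, $Y$ is $\sigma$-compact.
\end{sect}

\begin{sect}\label{p:log}
The map $L:D\to\mathbb{A}^1$, $t\mapsto\log(1+t)$, is a homomorphism for the multiplicative group law on $D$, and it is a $\mu_{p^\infty}$-torsor. Over the disc $|p^rz|\leq|p|^2$ it is induced from the $\mu_{p^r}$-torsor $(1+t)^{p^r}=\exp(p^rz)$. Hence $L$ is a small covering. For $f\in\cO(Y)$ we write $Z(f)\to Y$ for the pullback of $L$ along $f$. The torsor $Z(f+g)$ is the sum of $Z(f)$ and $Z(g)$.
\end{sect}

\begin{prop}\label{prop:disc}
Every quasi-projective $k$-variety $X$ has a surjective covering $X'\to X$ such that $X'$ is a closed analytic subspace of some $D^n$.
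\end{prop}

\begin{proof}
Gross and Hopkins construct a surjective \'etale map $\Phi:D^N\to\PP^N$ over $\QQ_p$, the period map of the Lubin--Tate space of height $N+1$ (\cite{GH} \S23). It is given by $N+1$ analytic functions without common zero, so $\Phi^*\cO(1)$ is trivial. By \cite{dJ} Prop.~7.2, $\Phi$ becomes a covering over the completed maximal unramified extension.

This property descends. It means that every point has an affinoid neighbourhood whose preimage has compact connected components. Such a neighbourhood can be chosen to be defined over a finite extension. The Galois group acts continuously, so a compact open component has a finite orbit. Hence the components are compact over the finite extension, too. Finally, being a covering is \'etale local on the base (\cite{dJ} Lem.~2.3).

Blowing up the boundary of a compactification, write $X=\bar X\setminus E$ with $\bar X$ projective and $E$ an effective Cartier divisor. Choose $\bar X\subset\PP^N$ such that $\cO(1)(E)$ is generated by global sections $\sigma_1,\dots,\sigma_m$. Over $X$ they are sections of $\cO(1)$, so they embed $X$ into the total space of $\cO(1)^{\oplus m}$ over $\PP^N$. This embedding is closed: over $\bar X$ it is locally given by the equations $wT_i=\sigma_i$, where $w$ is an equation of $E$. Thus $X\times_{\PP^N}D^N$ is closed in $D^N\times\mathbb{A}^m$. Let $X'\subset D^{N+m}$ be its preimage under $\mathrm{id}\times L^m$, and use \ref{p:cov}.
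\end{proof}

\subsection*{Sections.}
From now on, $X$ is a geometrically connected quasi-projective $k$-variety.

\begin{sect}\label{p:sections}
Fix $\bar x\in X(\bar k)$. For a covering $Y$ of $X$, let $F(Y)$ be the set of $\bar k$-points of $Y$ over $\bar x$. De Jong's group is $\Pi_X=\mathrm{Aut}(F)$, with the stabilizers of the elements of all $F(Y)$ as a basis of open subgroups. Its action on the sets $F(X_K)=\Hom_k(K,\bar k)$ defines $\Pi_X\to G_k$. A \textbf{section} is a continuous homomorphism $s$ splitting this map. It turns $F$ into a functor $F_s$ with values in discrete $G_k$-sets.

For $a\in X(k)$, let $F_a(Y)$ be the $G_k$-set of $\bar k$-points of $Y$ over $a$. We say that a natural transformation between such functors is \textbf{over $k$} if it is the identity on all the sets $\Hom_k(K,\bar k)$. By \cite{dJ} Thm.~2.9, the functors $F$ and $F_a$ are isomorphic as functors to sets. After composition with an element of $G_k$, an isomorphism is over $k$. It then transports the Galois action on $F_a$ to a section $s_a$, well defined up to conjugation by $\Delta_X$. Thus a section $s$ is conjugate to $s_a$ if and only if there is a $G_k$-equivariant isomorphism $F_s\to F_a$ over $k$.
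\end{sect}

\section{Coverings of Stein spaces}

\subsection*{Plurisubharmonic functions.}
We need a supply of real functions with acyclic sublevel sets.

\begin{sect}\label{p:qs}
Call a space \textbf{acyclic} if no coherent sheaf on it has higher cohomology. A space $\Omega$ is \textbf{quasi-Stein} if it is the union of affinoid domains $\Omega_1\subset\Omega_2\subset\cdots$, each of which is a Weierstrass domain of the next one and lies in its topological interior. By Kiehl's theorem, $\Omega$ is then acyclic, and $\cF(\Omega)$ is dense in $\cF(\Omega_j)$ for every coherent sheaf $\cF$ (\cite{KieB}; see \cite{MP} for Berkovich spaces). A space that is finite over a quasi-Stein space is quasi-Stein.

A \textbf{basic} open subset of $D^n$ is one defined by an inequality $\|t\|<\rho$ with $\rho<1$ and by finitely many inequalities $|f|<r$ or $|f|>r$, with $f\in k[t]$ and $r>0$. These sets are quasi-Stein and form a basis of the topology.
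\end{sect}

\begin{sect}\label{p:psh}
An \textbf{elementary} function on $D^n$ is a finite maximum of functions $c\ln|g|+b$ with $g\in k[t]$, $c\in\QQ_{>0}$ and $b\in\QQ\cdot\ln p$, where one of the $g$ is $1$. A real function on $D^n$ is \textbf{psh} if it is a limit of elementary functions, uniformly on compact sets. The psh functions contain the constants and are stable under sums, positive multiples, maxima and locally uniform limits.

Let $\lambda_1,\dots,\lambda_m$ be psh with values in $[0,R]$, and let $\Psi$ be a smooth convex function on $[0,R]^m$ which is non-decreasing in each variable. Then $\Psi(\lambda_1,\dots,\lambda_m)$ is psh, because $\Psi$ is a uniform limit of finite maxima of its tangent planes.
\end{sect}

\begin{lem}\label{lem:sublevel}
Let $\Omega$ be a quasi-Stein space over $D^n$, let $\varphi$ be the pullback to $\Omega$ of a psh function, and put $B=\{\varphi<0\}$. Then $B$ is quasi-Stein, and $\cF(\Omega)$ is dense in $\cF(B)$ for every coherent sheaf $\cF$ on $\Omega$.
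\end{lem}

\begin{proof}
Put $\delta_j=3^{-j}\ln p$ and choose an elementary $\varphi_j$ with $|\varphi_j-\varphi|\leq\delta_j$ on $\Omega_j$. Then $B_j=\Omega_j\cap\{\varphi_j\leq-3\delta_j\}$ is a Weierstrass domain of $\Omega_j$, hence of $\Omega_{j+1}$. On $B_j$ we have $\varphi\leq-2\delta_j$, so $B_j$ lies in the interior of $B_{j+1}$. The $B_j$ exhaust $B$, and $\cF(\Omega)$ is dense in each $\cF(B_j)$.
\end{proof}

\begin{lem}\label{lem:partition}
Let $(U_\alpha)$ be a locally finite cover of $D^n$ by relatively compact open sets. There are a continuous partition of unity $(\theta_\alpha)$ with $\supp\theta_\alpha\subset U_\alpha$ and a function $\psi\geq0$ such that $\psi+\sum_\alpha c_\alpha\theta_\alpha$ is psh for all choices of $c_\alpha\in[-1,1]$.
\end{lem}

\begin{proof}
We first construct a cut-off function at a point $x\in U_\alpha$. There are polynomials $f_1,\dots,f_m$ and $\delta>0$ such that $U_\alpha$ contains all points where each $|f_i|$ differs from $|f_i(x)|$ by less than $2\delta$. Suppose $\rho=\|t(x)\|>0$, and choose $l$ with $|t_l(x)|=\rho$. Put
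\[
\lambda_0=\ln^+\bigl(|t_l|/\rho^2\bigr),\qquad
\lambda_i=\ln^+\bigl(|t_l^rf_i|/(\rho^r\delta)\bigr)\quad(1\leq i\leq m).
\]
These functions are bounded and psh. We take $r$ so large that all of them vanish on $\{\|t\|\leq\rho^2\}$. If the vector $\lambda(x')$ is close to $\lambda(x)$, then $|t_l(x')|$ is close to $\rho$ and $\max(|f_i(x')|,\delta)$ is close to $\max(|f_i(x)|,\delta)$, so $x'\in U_\alpha$. If $\rho=0$, the functions $\lambda_i=\ln^+(|f_i|/\delta)$ have this last property. In both cases a suitable smooth function of $\lambda$ is a function $\beta:D^n\to[0,1]$ which equals $1$ near $x$ and has support in $U_\alpha$.

Choose compact subsets of the $U_\alpha$ that cover $D^n$, and cover each of them by finitely many sets $\{\beta=1\}$. We get a sequence $\beta_1,\beta_2,\dots$ with locally finite supports, whose centres $x_\nu$ satisfy $\|t(x_\nu)\|\to1$. Put $\vartheta_\nu=\beta_\nu\prod_\mu(1-\beta_\mu)$, the product being over the $\mu<\nu$ for which $\supp\beta_\mu$ meets $\supp\beta_\nu$. This is a partition of unity.

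We have $\vartheta_\nu=\Theta(\lambda)$, where $\Theta$ is smooth and $\lambda$ is now the list of all functions used for the factors of $\vartheta_\nu$. They take values in some $[0,R]$. For large $b$ and all $|c|\leq1$, the function $b\sum_i(\xi_i^2+\xi_i)+c\,\Theta(\xi)$ is convex and non-decreasing in each variable on the cube $0\leq\xi_i\leq R$. So $\psi_\nu+c\vartheta_\nu$ is psh, where $\psi_\nu=b\sum_i(\lambda_i^2+\lambda_i)$.

Each $\beta_\mu$ occurs in only finitely many $\vartheta_\nu$, and $\|t(x_\mu)\|\to1$. Hence on any compact set almost all $\psi_\nu$ vanish. Let $\psi=\sum\psi_\nu$, and let $\theta_\alpha$ be the sum of the finitely many $\vartheta_\nu$ chosen for $U_\alpha$.
\end{proof}

\subsection*{The covering theorem.}
We will use the theorem of L.~Schwartz on compact perturbations. Over our locally compact field it has a short proof.

\begin{lem}\label{lem:schwartz}
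Let $u,v:E\to E'$ be continuous linear maps of Fr\'echet spaces over $k$, with $u$ surjective and $v$ compact. Then $u-v$ has finite-dimensional cokernel.
\end{lem}

\begin{proof}
Let $N\subset E$ be an open $\fo$-submodule for which the closure $Q$ of $v(N)$ is compact. Since $p\,u(N)$ is open, finitely many of its translates cover $Q$. After dividing $E'$ by a finite-dimensional subspace, we may therefore assume $Q\subset p\,u(N)$. Compact sets lift along open surjections of complete metrizable groups, so $Q\subset p\,u(Q')$ with $Q'\subset N$ compact. For $z\in Q$, write $z=p\,u(x_0)$ with $x_0\in Q'$. Then $z-(u-v)(px_0)\in pQ$. Iterating gives $z=(u-v)(\sum p^{i+1}x_i)$ with $x_i\in Q'$. So the image of $u-v$ contains $v(E)$, and therefore $u(E)=E'$.
\end{proof}

\begin{thm}\label{thm:stein}
If $\pi:Y\to D^n$ is locally ind-finite, then $Y$ is acyclic. In particular, every covering of a closed subspace of $D^n$ is acyclic.
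\end{thm}

\begin{proof}
We may assume that $Y$ is connected. Let $\cF$ be a coherent sheaf on $Y$.

\smallskip\noindent\textbf{Step 1: An exhaustion function.}
Take $(U_\alpha)$ and $h$ as in \ref{p:charts}, and $\theta_\alpha,\psi$ as in Lem.~\ref{lem:partition}. For a chart $V$ over $U_\alpha$, let $\theta_V$ be $\theta_\alpha\circ\pi$ on $V$ and zero elsewhere. The $\theta_V$ form a partition of unity on $Y$. The function $d=\sum_Vh(V)\theta_V$ is continuous and non-negative, and its sublevel sets $\{d\leq c\}$ are compact.

Choose a locally finite cover $U'_1,U'_2,\dots$ of $D^n$ by non-empty basic open sets such that, for all $j$ and $\alpha$, the set $U'_j$ lies in $U_\alpha$ or misses $\supp\theta_\alpha$. Let $\theta'_j,\psi'$ be given by Lem.~\ref{lem:partition} for this cover, and put
\[
\varphi_j=d+(\psi+\psi'-\theta'_1-\dots-\theta'_j)\circ\pi\qquad(j\geq0).
\]
Let $\Omega$ be a connected component of some $\pi^{-1}(U'_l)$. It is finite over $U'_l$, hence quasi-Stein. For each $\alpha$ with $U'_l\subset U_\alpha$, it lies in one chart over $U_\alpha$. These charts meet each other, so their values of $h$ differ by at most $1$. Thus $d=h_0+\sum c_\alpha\theta_\alpha\circ\pi$ on $\Omega$, with a constant $h_0$ and $c_\alpha\in\{0,1\}$. It follows that every $\varphi_j|_\Omega$ is the pullback of a psh function.

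\smallskip\noindent\textbf{Step 2: A chain of bumps.}
For integers $c,j\geq0$, the open set $W_{c,j}=\{\varphi_j<c\}$ is relatively compact. We have $W_{0,0}=\emptyset$, and $W_{c,j}=W_{c+1,0}$ for $j$ large in terms of $c$. Moreover,
\[
W_{c,j}=W_{c,j-1}\cup\bigl(W_{c,j}\cap\pi^{-1}(U'_j)\bigr).
\]
Renumbering and applying Lem.~\ref{lem:sublevel} to each $\Omega$, we get an exhaustion $\emptyset=W_0\subset W_1\subset\cdots$ of $Y$ by relatively compact open sets with the following property: $W_{i+1}=W_i\cup B_i$, where $B_i$ and $B_i\cap W_i$ are open and acyclic, and $\cF(B_i)$ is dense in $\cF(B_i\cap W_i)$.

By the Mayer--Vietoris sequence, $\HH^q(W_{i+1},\cF)\to\HH^q(W_i,\cF)$ is surjective for $q=1$ and bijective for $q\geq2$. Hence $\HH^q(W_i,\cF)=0$ for $q\geq2$.

\smallskip\noindent\textbf{Step 3: Finiteness.}
Fix $i$, and choose $i'$ such that $W_i$ is relatively compact in $W_{i'}$. Cover the closure of $W_i$ by finitely many open sets $O_l$, each relatively compact in a quasi-Stein open set $O'_l\subset W_{i'}$. Let $\mathfrak U$ be a countable cover of $W_i$ by quasi-Stein open sets which refines $(O_l)$. The restriction of \v{C}ech cocycles
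\[
v:Z^1((O'_l),\cF)\longrightarrow Z^1(\mathfrak U,\cF)
\]
is compact. Indeed, $Y$ has no boundary, and restriction to a relatively compact affinoid subdomain is completely continuous (\cite{KieA}), hence compact over $k$.

By Step 2, every class in $\HH^1(W_i,\cF)$ extends to $W_{i'}$. So the sum of $v$ and the coboundary map $C^0(\mathfrak U,\cF)\to Z^1(\mathfrak U,\cF)$ is surjective. By Lem.~\ref{lem:schwartz}, $\HH^1(W_i,\cF)$ has finite dimension.

\smallskip\noindent\textbf{Step 4: Vanishing.}
Suppose $\HH^1(W_i,\cF)=0$, as is true for $i=0$. Then $\HH^1(W_{i+1},\cF)$ is the cokernel of the difference map
\begin{equation}\label{eq:mv}
\cF(W_i)\oplus\cF(B_i)\longrightarrow\cF(B_i\cap W_i).
\end{equation}
The image of this map of Fr\'echet spaces is dense. It has finite codimension, hence is closed. So \eqref{eq:mv} is surjective, and $\HH^1(W_i,\cF)=0$ for all $i$ by induction.

Being surjective, \eqref{eq:mv} is open. Given $f\in\cF(W_i)$, choose $g\in\cF(B_i)$ close to $f$ on $B_i\cap W_i$, and write $f-g=f'-g'$ with small $f'\in\cF(W_i)$ and $g'\in\cF(B_i)$. Then $f-f'$ extends to $W_{i+1}$. Thus $\cF(W_{i+1})$ is dense in $\cF(W_i)$. The Mittag-Leffler theorem gives $\varprojlim^1\cF(W_i)=0$, and so $\HH^q(Y,\cF)=0$ for all $q\geq1$.
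\end{proof}

\section{The value of a function at a section}

\subsection*{Logarithmic torsors.}
Fix a section $s$ of $\Pi_X\to G_k$.

\begin{sect}\label{p:nbhd}
A \textbf{$K$-neighbourhood} $(Y,y)$ of $s$ is a covering $Y$ of $X$ with an $X$-morphism to $X_K$, together with a $G_K$-fixed element $y\in F_s(Y)$ lying over the inclusion $K\subset\bar k$.

Let $Z\to Y$ be a morphism of coverings of $X$; by \ref{p:cov}, any small covering of $Y$ will do. We write $Z_y$ for the fibre of $F_s(Z)\to F_s(Y)$ over $y$. This is the ordinary fibre of $Z$ at the $\bar k$-point $y$, with an action of $G_K$ given by $s$. A discrete $G_K$-module $M$ defines an ind-finite covering of $Y$. Its fibre is $M$ with the given action, because $s$ is a section.

An $M$-torsor $Z\to Y$ as above therefore has a class $[Z_y]\in\HH^1(K,M)$, additive in $Z$ and functorial in $M$. The class does not change under pullback along a morphism of $K$-neighbourhoods, e.g., under passage to the connected component of $y$. For $K'/K$ finite, $Y\otimes_KK'$ is a $K'$-neighbourhood, and pullback to it restricts the class to $G_{K'}$.
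\end{sect}

\begin{sect}\label{p:kummer}
Let $V_K=\HH^1(K,\QQ_p(1))$, and let $\Lambda_K\subset V_K$ be the image of $\HH^1(K,\ZZ_p(1))$. By Kummer theory, $\HH^1(K,\mu_{p^\infty})=V_K/\Lambda_K$, and $V_K$ is the inverse limit of this group under multiplication by $p$. Let $\mathrm{Exp}:K\to V_K$ be the $\QQ_p$-linear injection which sends each sufficiently small $c$ to the Kummer class of $\exp(c)$. If $\mathfrak m_K$ is the maximal ideal of the valuation ring of $K$, then
\begin{equation}\label{eq:lattice}
\mathrm{Exp}^{-1}(\Lambda_K)=\log(1+\mathfrak m_K).
\end{equation}
For a $K$-neighbourhood $(Y,y)$, we define an additive map
\[
e:\cO(Y)\longrightarrow V_K,\qquad e(f)=\bigl([Z(f/p^r)_y]\bigr)_{r\geq0}.
\]
If $|f|\leq|p|^2$ on $Y$, then the torsors of $p^r$-th roots of $\exp(f)$ have classes $\kappa_r(f)\in\HH^1(K,\mu_{p^r})$. They form an element $\kappa(f)\in\HH^1(K,\ZZ_p(1))$, which maps to $e(f)$ by \ref{p:log}. In particular, $e(c)=\mathrm{Exp}(c)$ for constants $c\in K$.

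If $e(f)=\mathrm{Exp}(b)$ with $b\in K$, we say that $f$ has the \textbf{value} $\ev_y(f)=b$. Values are preserved by morphisms of neighbourhoods and by extension of $K$.
\end{sect}

\begin{prop}\label{prop:value}
Let $(Y,y)$ be a $K$-neighbourhood of $s$. Every $f\in\cO(Y)$ has a value, and $\ev_y:\cO(Y)\to K$ is a continuous homomorphism of $K$-algebras.
\end{prop}

The proof takes up the rest of this section.

\begin{lem}\label{lem:cont}
The map $e$ is continuous. In particular, it is $\QQ_p$-linear.
\end{lem}

\begin{proof}
We may assume that $Y$ is connected, so that $\cO(Y)$ is metrizable by \ref{p:charts}. It suffices to show that $f_i\to0$ implies $[Z(f_i)_y]=0$ for almost all $i$.

Let $U\subset Y$ be open and relatively compact. There is an $N$ such that $|f_i|\leq|p|^2$ on $U$ for $i>N$, and then $\exp(f_i)$ trivializes $Z(f_i)$ over $U$. Consider the torsor under $M=\bigoplus_{i\geq1}\mu_{p^\infty}$ over $U$ that is induced from $Z(f_1)\times_Y\dots\times_YZ(f_N)$. By means of these trivializations it is independent of $N$. So these torsors glue to a small $M$-torsor $Z\to Y$ with $i$-th component $Z(f_i)$. Its class lies in $\HH^1(K,M)=\bigoplus_i\HH^1(K,\mu_{p^\infty})$, so almost all of its components vanish.
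\end{proof}

\begin{lem}\label{lem:linear}
Every bounded function on $Y$ has a value, and $\ev_y$ is $K$-linear on the bounded functions.
\end{lem}

\begin{proof}
Let $f$ be bounded. We claim that the $\QQ_p$-linear form
\begin{equation}\label{eq:form}
K\otimes_{\QQ_p}\HH^1(K,\QQ_p)\longrightarrow\HH^2(K,\QQ_p(1))=\QQ_p,\qquad c\otimes\chi\longmapsto e(cf)\cup\chi,
\end{equation}
vanishes on the kernel of the natural map $K\otimes_{\QQ_p}\HH^1(K,\QQ_p)\to\HH^1(K,C)$.

Let $\sum c_i\otimes\chi_i$ be in this kernel. Multiplying by powers of $p$, we may assume that $|f|\leq|p|^2$, that the $c_i$ and $\chi_i$ are integral, and that $\sum c_i\chi_i$ is the coboundary of an integral element of $C$. Then $\sum c_i\cup\chi_i=0$ in $\HH^1(K,\bar\fo/p^r)$ for all $r$.

View the discrete $G_K$-module $\bar\fo$ as a covering of $Y$, with its tautological function $c$. The pairs $(c,w)$ with $w^{p^r}=\exp(cf)$ form an ind-finite covering $E$ of $Y$, which is a commutative group extension of $\bar\fo$ by $\mu_{p^r}$. Since $\bar\fo$ is torsion free, its fibre gives an exact sequence of discrete $G_K$-modules
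\[
0\longrightarrow\mu_{p^r}\longrightarrow E_y/p^r\longrightarrow\bar\fo/p^r\longrightarrow0 .
\]
The connecting map sends $c_i$ to $\kappa_r(c_if)$, and hence $c_i\cup\chi_i$ to $\kappa_r(c_if)\cup\chi_i$. Therefore $\sum\kappa_r(c_if)\cup\chi_i=0$ for all $r$. This proves the claim.

By Tate's theorem (\cite{Tate} \S3.3), $\HH^1(K,C)$ is a $K$-vector space of dimension one, generated by the logarithm of the cyclotomic character. So \eqref{eq:form} comes from a unique $\QQ_p$-linear form $\ell_f$ on $\HH^1(K,C)$. By local duality, the pairing of $V_K$ with $\HH^1(K,\QQ_p)$ is perfect. In particular, the form $\ell_1$ of the constant function $1$ is non-zero. Hence $\ell_f(\xi)=\ell_1(b\xi)$ for some $b\in K$ and all $\xi$. This says that $e(cf)\cup\chi=\mathrm{Exp}(cb)\cup\chi$ for all $c$ and $\chi$. Using duality again, we get $e(cf)=\mathrm{Exp}(cb)$ for all $c\in K$.
\end{proof}

Since $\mathrm{Exp}$ is a closed embedding, the two lemmas show that $\ev_y$ is defined, continuous and $K$-linear on the closure of the bounded functions in $\cO(Y)$.

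\subsection*{Multiplicativity.}
Let $\varpi$ be a uniformizer of $K$, and put $\gamma=\max_{j\geq1}|\varpi^j/j|$. This constant depends on $K$ but not on the neighbourhood.

\begin{lem}\label{lem:estimate}
If $u\in\cO(Y)$ satisfies $|u|<1$ at every point, then $|\ev_y(u^m)|\leq\gamma\,|m|$ for all $m\geq1$. In particular, $|\ev_y(g)|\leq p\gamma\sup_Y|g|$ for every bounded $g$.
\end{lem}

\begin{proof}
The series $\sum u^m/m$ converges in $\cO(Y)$, so $b_m=\ev_y(u^m)/m$ tends to zero. Let $N$ be prime to $p$, let $K'=K(\mu_N)$, and let $\zeta\in\mu_N$. On $Y\otimes_KK'$ the torsor $Z(\log(1-\zeta u))$ has a section, so $e(\log(1-\zeta u))\in\Lambda_{K'}$. By continuity and $K'$-linearity, the value of this function is $-\sum_m\zeta^mb_m$. As $K'/K$ is unramified, \eqref{eq:lattice} gives
\[
\Bigl|\sum_{m\geq1}\zeta^mb_m\Bigr|\leq\gamma .
\]
Averaging over $\zeta$, we find $|\sum_{m'\equiv m\,(N)}b_{m'}|\leq\gamma$ for each $m$. Letting $N\to\infty$ gives $|b_m|\leq\gamma$. The second assertion follows from the case $m=1$ by scaling.
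\end{proof}

\begin{lem}\label{lem:square}
If $f$ is bounded and $\ev_y(f)=0$, then $\ev_y(f^2)=0$.
\end{lem}

\begin{proof}
After multiplying $f$ by a power of $p$, we have $|f|\leq|p|^2$ and $\kappa(f)=0$. Let $r\geq1$, and let $Y'\to Y$ be the finite \'etale covering $(1+u)^{p^r}=\exp(f)$. Since $\kappa_r(f)=0$, there is a $G_K$-fixed element $y'\in Y'_y$, and $(Y',y')$ is a $K$-neighbourhood. Reducing the equation modulo $p$ shows that $|u|\leq p^{-1/p^r}$ on $Y'$. We have $f=p^r\log(1+u)$. Squaring the series and putting $\sigma_m=\sum_{j=1}^{m-1}1/j$, we get
\[
\ev_y(f^2)=2p^{2r}\sum_{m\geq2}(-1)^m\,\sigma_m\,\frac{\ev_{y'}(u^m)}{m}.
\]
Note that $|\sigma_m|\leq m$ and $|1/m|\leq m$. For $m\leq rp^r$, the first estimate of Lem.~\ref{lem:estimate} bounds the $m$-th term, including the factor $2p^{2r}$, by $\gamma\,r\,p^{-r}$. For $x=m/p^r>r$, the second estimate bounds it by $p\gamma\,x^2p^{-x}$. Both bounds tend to zero with $r$, uniformly in $m$, while the left hand side does not depend on $r$.
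\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:value}]
Lem.~\ref{lem:square}, applied to $f-\ev_y(f)$, gives $\ev_y(f^2)=\ev_y(f)^2$ for bounded $f$. By polarization and continuity, $\ev_y$ is a homomorphism of $K$-algebras on the closure of the bounded functions.

Now let $f\in\cO(Y)$ be arbitrary. For large $N$ the class $[Z(p^Nf)_y]$ vanishes, so $Z(p^Nf)$ can be made into a $K$-neighbourhood over $(Y,y)$. On it we have $p^Nf=\log(1+u)$ with $|u|<1$, so $f$ is a limit of polynomials in the bounded function $u$. Repeating this, we can put any finite set of functions into the closure of the bounded functions on a suitable neighbourhood. Hence every function has a value, and $\ev_y$ is a homomorphism of $K$-algebras. It is continuous by Lem.~\ref{lem:cont}.
\end{proof}

\section{Sections and rational points}

\subsection*{The point of a section.}
We keep the section $s$, and we fix a covering $X'\subset D^n$ of $X$ as in Prop.~\ref{prop:disc}.

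\begin{sect}\label{p:general}
Let $Y$ be any covering of $X$ and let $y\in F_s(Y)$. Choose $K$ such that $G_K$ fixes $y$. Then $Y_K$ is a $K$-neighbourhood, and Prop.~\ref{prop:value} gives a continuous homomorphism of $k$-algebras $\ev_y:\cO(Y)\to K\subset\bar k$. It is independent of $K$, it is compatible with morphisms of coverings, and it factors through the connected component of $y$. An element $\sigma\in G_k$ carries the $G_K$-torsor $Z(f)_y$ to the $G_{\sigma K}$-torsor $Z(f)_{s(\sigma)y}$. Hence $\ev_{s(\sigma)y}=\sigma\circ\ev_y$.
\end{sect}

\begin{prop}\label{prop:point}
There is a unique pair $(a,\eta)$ consisting of a point $a\in X(k)$ and a $G_k$-equivariant natural transformation $\eta:F_s\to F_a$ over $k$.
\end{prop}

\begin{proof}
First let $Y$ be a covering of $X$ which admits a morphism to $X'$, and let $y\in F_s(Y)$. We claim that there is a unique $\eta(y)\in Y(\bar k)$ with
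\begin{equation}\label{eq:eta}
f(\eta(y))=\ev_y(f)\qquad\text{for all }f\in\cO(Y).
\end{equation}
By Thm.~\ref{thm:stein}, $Y$ is acyclic. So $\cO(Y)$ separates $\bar k$-points, which gives uniqueness.

For existence we may assume that $Y$ is connected. Let $g_i\in k[t_i]$ be the minimal polynomial of $\ev_y(t_i)$, and let $Y_0\subset Y$ be the closed subspace defined by $g_1,\dots,g_n$. It lies over finitely many closed points of $D^n$. Hence $\cO(Y_0)$ is a countable product $\prod R_j$ of finite local $k$-algebras. By acyclicity,
\[
\cO(Y)/(g_1,\dots,g_n)=\prod R_j ,
\]
and by the open mapping theorem the quotient topology is the product topology. So $\ev_y$ induces a continuous homomorphism $\prod R_j\to K$. The sum of the idempotents of the factors converges to $1$, so one of them is sent to $1$. Thus $\ev_y$ factors through a single $R_j$, and this defines $\eta(y)$.

By uniqueness and \ref{p:general}, $\eta$ is equivariant and natural in such $Y$. For an arbitrary covering $Y$ and $y\in F_s(Y)$, choose $x'\in F_s(X')$. Define $\eta(y)$ as the image in $Y$ of the point $\eta(y,x')$ of $Y\times_XX'$. Comparing two choices on $Y\times_XX'\times_XX'$ shows that this does not depend on $x'$. We obtain natural equivariant maps $\eta:F_s(Y)\to Y(\bar k)$.

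For $Y=X$ the source is a single element, so its image is a point $a\in X(k)$. By naturality, $\eta$ takes values in $F_a$. It is over $k$, because a constant function has itself as its value (see \ref{p:kummer}).

Conversely, let $(a,\eta)$ be any pair as in the statement. If $G_K$ fixes $y$, then $\eta$ identifies the $G_K$-torsor $Z(f/p^r)_y$ with $L^{-1}(f(\eta(y))/p^r)$ for every $r$. So \eqref{eq:eta} holds, and the pair is the one just constructed.
\end{proof}

\subsection*{Extension of torsors.}
To see that $\eta$ is onto, we will detect a given element of $F_a(Y)$ by a torsor under a direct sum indexed by the fibres of $Y$. The next two statements provide such torsors.

\begin{sect}\label{p:tower}
Let $\nu_r:D^n\otimes_kk(\mu_{p^r})\to D^n$ be the finite \'etale map that raises each $1+t_i$ to the power $p^r$. Put $A=\varinjlim_r\nu_{r*}\FF_p$. This \'etale sheaf is a union of finite local systems, and it contains $\FF_p$. We denote its pullbacks by $A$, too.

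Its stalk $A_0$ at the origin satisfies $\HH^1(k,A_0)\neq0$. Indeed, $G_{k(\mu_{p^\infty})}$ acts trivially on $A_0$, so it is enough to find a character $G_k\to\FF_p$ which is non-trivial on this subgroup. For odd $p$, the group $\mathrm{Gal}(k(\mu_{p^\infty})/k)$ is procyclic and $\dim\HH^1(k,\FF_p)\geq2$. For $p=2$, it is generated by two elements and the dimension is at least $3$.
\end{sect}

\begin{lem}\label{lem:AS}
Let $P$ be a rational subdomain of a closed polydisc in $D^n$. Let $V'$ be finite \'etale over a reduced closed subspace of $P$, and let $V\subset V'$ be a Weierstrass domain. Then $\HH^1(V',A)\to\HH^1(V,A)$ is surjective.
\end{lem}

\begin{proof}
Let $V_r$ be the pullback of $V$ along $\nu_r$, and let $R$ be the completion of $\varinjlim\cO(V_r)$ for the spectral norm. Define $R'$ in the same way from $V'$. Cohomology of an affinoid commutes with filtered colimits, and this completion does not change the category of finite \'etale algebras (\cite{KL} \S\S2.6, 2.8). So the map in question is $\HH^1(R',\FF_p)\to\HH^1(R,\FF_p)$.

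The space $P$ is a rational subdomain of the torus $\{|1+t_i|=1\}$, and the $\nu_r$ form the standard perfectoid tower over it. Affinoid perfectoid spaces are stable under rational localization, finite \'etale extension and passage to Zariski closed subsets (\cite{Sz1} Thms.~6.3 and 7.9, \cite{Sz2} \S II.2). Hence $R'$ and $R$ are perfectoid. Tilting preserves finite \'etale algebras, so Artin--Schreier theory identifies our map with
\[
R'^\flat/(\mathrm{Frob}-1)R'^\flat\longrightarrow R^\flat/(\mathrm{Frob}-1)R^\flat .
\]
Write $V=\{|f_1|\leq1,\dots,|f_m|\leq1\}$. By the approximation lemma (\cite{Sz1} Cor.~6.7), there are $g_i\in R'^\flat$ such that $|f_i|\leq1$ and $|g_i^\sharp|\leq1$ define the same subset. So $R^\flat$ is the localization of $R'^\flat$ to $\{|g_1|\leq1,\dots,|g_m|\leq1\}$, and $R'^\flat$ has dense image in $R^\flat$. The subgroup $(\mathrm{Frob}-1)R^\flat$ contains all topologically nilpotent elements, hence is open. The lemma follows.
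\end{proof}

\begin{prop}\label{prop:extend}
Let $S\subset D^n$ be a reduced closed subspace containing the origin, and let $Y\to S$ be a covering. Put $M=\FF_p[Y]\otimes A$, where $\FF_p[Y]$ is the free sheaf of $\FF_p$-modules on $Y$. Then $\HH^1(S,M)\to\HH^1(k,M_0)$ is surjective.
\end{prop}

\begin{proof}
Choose a locally finite open cover $U_1,U_2,\dots$ of $D^n$ and affinoids $P_j\supset U_j$ as in Lem.~\ref{lem:AS} such that $Y$ is ind-finite over $S\cap P_j$. Over $S\cap P_j$, the sheaf $M$ is the direct sum of the direct images of $A$ from the finite pieces. So by Lem.~\ref{lem:AS}, for every Weierstrass domain $P\subset P_j$, every $M$-torsor on $S\cap P$ extends to $S\cap P_j$.

Take $\theta_j,\psi$ as in Lem.~\ref{lem:partition}. For a constant $N>0$, put
\[
\varphi_j=\max(\ln\|t\|,-2N)-\ln(1-\|t\|)+\psi-\theta_1-\dots-\theta_j\qquad(j\geq0).
\]
These functions are psh by \ref{p:psh}, and their sublevel sets $Q_{c,j}=S\cap\{\varphi_j\leq c\}$ are compact.

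A given class in $\HH^1(k,M_0)$ comes from a finite local subsystem of $M$ near the origin. So it extends to a torsor $T$ on a neighbourhood of the origin in $S$ (\cite{Ber} Thm.~3.4.1). For large $N$, this neighbourhood contains $Q_{-N,0}$, and $\varphi_0(0)<-N$.

Suppose that $T$ is defined on a neighbourhood of $Q_{c,j-1}$, hence on $S\cap\{\varphi_{j-1}<c+4\delta\}$ for some $\delta>0$. Approximating $\varphi_{j-1}$ by an elementary function, we find a Weierstrass domain $P\subset P_j$ with
\[
P_j\cap\{\varphi_{j-1}<c+\delta\}\ \subset\ P\ \subset\ \{\varphi_{j-1}<c+4\delta\}.
\]
Extend $T|_{S\cap P}$ to a torsor $T'$ on $S\cap P_j$. Glue $T$ over $S\cap\{\varphi_{j-1}<c+\delta\}$ to $T'$ over $S\cap U_j$. As $\varphi_j=\varphi_{j-1}$ outside $U_j$, the result is defined on a neighbourhood of $Q_{c,j}$. It agrees with $T$ where $\varphi_{j-1}<c$.

After finitely many steps we reach $Q_{c,j}=Q_{c+1,0}$. Starting with $c=-N$ and continuing in this way, we obtain a torsor on all of $S$ with the prescribed fibre at the origin.
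\end{proof}

\subsection*{The section conjecture.}
We can now prove Thm.~A.

\begin{thm}\label{thm:main}
Every section $s$ of $\Pi_X\to G_k$ is $\Delta_X$-conjugate to $s_a$ for a unique $a\in X(k)$.
\end{thm}

\begin{proof}
By \ref{p:sections} and Prop.~\ref{prop:point}, it remains to show that $\eta:F_s(Y)\to F_a(Y)$ is bijective for every covering $Y$ of $X$. It is injective, because the complement of the diagonal in $Y\times_XY$ is a covering, and $\eta$ is natural for its inclusion.

Let $b\in F_a(Y)$. Choose $x'\in F_s(X')$, and choose $K$ such that $G_K$ fixes $x'$ and $b$. Then $S=X'_K$ is a $K$-neighbourhood, pointed by $x'$, and $\eta(x')$ is a $K$-point of $S\subset D^n_K$. After a translation we may assume that this point is the origin. We apply \ref{p:tower} and Prop.~\ref{prop:extend}, over $K$, to the covering $Y\times_XS$ of $S$. The stalk of the sheaf $M$ at the origin is
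\[
M_0=\bigoplus_{F_a(Y)}A_0 ,
\]
and the summand with index $b$ is a direct factor as a $G_K$-module. Hence there is an $M$-torsor $T$ on $S$ such that the $b$-component of $[T_0]\in\HH^1(K,M_0)$ is non-zero.

The sheaves $M$ and $T$ are represented by coverings of $X$. To see this, let $U\subset X$ be an affinoid domain over which both $S$ and $Y$ are ind-finite, and let $V\subset S$ be a finite piece over $U$. Then $M|_V$ is a filtered union of finite local systems. Since $V$ is affinoid, $T|_V$ is induced from a torsor under one of them. So $M|_V$ and $T|_V$ are disjoint unions of finite \'etale spaces over $V$, and hence over $U$. The interiors of such $U$ cover $X$.

Therefore $\eta$ gives a $G_K$-equivariant homomorphism $M_{x'}\to M_0$ and a compatible map of torsors $T_{x'}\to T_0$. It follows that $[T_0]$ is the image of $[T_{x'}]\in\HH^1(K,M_{x'})$. The group $M_{x'}$ is generated by the elements $y\otimes\xi$ with $y\in F_s(Y)$ and $\xi\in A_{x'}$. By naturality for the morphism of coverings $Y\times_XA\to M$, such an element is sent to $\eta(y)\otimes\eta(\xi)$. So if $b$ were not in the image of $\eta$, the projection of $M_{x'}$ to the $b$-summand of $M_0$ would be zero. This contradicts the choice of $T$.
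\end{proof}

\begin{rem}
Quasi-projectivity was used only through Prop.~\ref{prop:disc}. So the theorem holds for every connected, reduced, $\sigma$-compact analytic space which has a surjective covering by a closed subspace of some $D^n$. By \ref{p:log}, this includes all connected reduced closed analytic subspaces of affine space.
\end{rem}

\subsection*{Application: Profinite sections and reductions.}
Restriction of the fibre functor to algebraic finite \'etale coverings gives a homomorphism $\Pi_X\to\pi_1(X)$ over $G_k$. We say that a conjugacy class of sections of $\pi_1(X)\to G_k$ \textbf{lifts} if it contains the image of a section of $\Pi_X\to G_k$.

\begin{cor}\label{cor:app}
Let $X$ be a geometrically connected quasi-projective $k$-variety.
\begin{enumerate}
\item[(i)] $\Pi_X\to G_k$ has a section if and only if $X(k)\neq\emptyset$. In particular, a Brauer--Severi variety with such a section is split.
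\item[(ii)] A class of sections of $\pi_1(X)\to G_k$ comes from a rational point if and only if it lifts.
\item[(iii)] Let $X$ be projective, with a proper flat model $\mathfrak X/\fo$. A class that lifts is induced by a homotopy rational point of $X$ which specializes, in the sense of \cite{Sch1} Def.~3.1, to a homotopy rational point of the reduced special fibre.
\end{enumerate}
\end{cor}

\begin{proof}
The image of $s_a$ in $\pi_1(X)$ is the usual section of the point $a$. So (i) and (ii) follow from Thm.~\ref{thm:main}. In (iii), the point $a$ extends to an $\fo$-point of $\mathfrak X$. By functoriality of the \'etale homotopy type, the homotopy rational points given by $a$ and by its reduction are compatible with the specialization map.
\end{proof}

\end{document}
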